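\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\pb}{\bar{\mathfrak{p}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nm}{\mathrm{N}}
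\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\diag}{\mathrm{diag}}

\title[Factorizations of $p$-adic $L$-functions for $\GL_3$]{On factorizations of $p$-adic $L$-functions associated to $\GL_3$ over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Gross's factorization of Katz's $p$-adic $L$-function from $\GL_1$ to $\GL_3$. Let $\pi$ be a nearly ordinary regular algebraic cuspidal representation of $\GL_3$ over $\Q$, not necessarily self-dual, and $K$ an imaginary quadratic field in which the odd prime $p$ splits. We construct a two-variable $p$-adic $L$-function for the base change of $\pi$ to $K$. We prove that on the cyclotomic line, where there are no critical values, it is an explicit constant times a product of two $p$-adic $L$-functions over $\Q$. As applications, we obtain trivial zeros outside the range of interpolation and the non-vanishing of almost all central values in the $\Z_p^2$-extension of $K$.
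\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{1}

Let $K$ be an imaginary quadratic field with discriminant $-D$ and quadratic character $\varepsilon$, $p$ an odd prime with $pO_K=\p\pb$ split, and $\pi$ a regular algebraic cuspidal automorphic representation of $\GL_3(\A_\Q)$. The base change $\pi_K$ satisfies
\begin{equation}\label{eq:artin}
L(s,\pi_K)=L(s,\pi)L(s,\pi\otimes\varepsilon).
\end{equation}
Our aim is to prove the corresponding identity between $p$-adic $L$-functions (cf. Theorem \ref{thm:main}).

Such an identity is predicted for every $\GL_n$ by the $p$-adic Artin formalism. For even $n$, cyclotomic twists of $\pi_K$ have critical values, and one can compare interpolation formulas; see \cite{BW} for $n=2$. For odd $n$ they have none, so \eqref{eq:artin} gives no direct information. The case $n=1$ is Gross's theorem \cite{Gr} that Katz's $p$-adic $L$-function restricts to a product of two Kubota--Leopoldt functions. To our knowledge, the problem has been open for cuspidal representations of every odd rank $n>1$. We treat $n=3$; larger $n$ is not covered by our method. Related factorizations outside the range of interpolation include Dasgupta's theorem on the Rankin square of a modular form \cite{Da}, and the results and conjectures of \cite{BS, BRS} on triple products and on $\mathrm{GSp}_4\times\GL_2\times\GL_2$.

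We fix embeddings of $\Qb$ into $\CC$ and $\CC_p$, the latter inducing $\p$, and put $\sqrt{-D}=i\sqrt D$. After a twist, $\pi$ is unitary of cohomological weight $(k,0,-k)$ with $k\ge0$. We write $\delta\in\{\pm1\}$ for the value at $-1$ of the central character of $\pi_\infty$.

\begin{dfn}\label{dfn:ord}
We call $\pi$ \emph{nearly ordinary} at $p$ if $\pi_p$ is a quotient of the normalized induction $I(\xi_1,\xi_2,\xi_3)$ from the lower triangular Borel subgroup, for smooth characters $\xi_i\colon\Q_p^\times\to\Qb^\times$ with
\[
v_p(\xi_1(p))=-k-1,\qquad v_p(\xi_2(p))=0,\qquad v_p(\xi_3(p))=k+1.
\]
\end{dfn}

This is the usual near-ordinarity for the Borel subgroup, and we assume it throughout. For unramified $\pi_p$ it prescribes the valuations of the Satake parameters. For a smooth character $\rho\colon\Q_p^\times\to\Qb^\times$ with $v_p(\rho(p))=0$, we define
\[
e^+(\rho)\coloneqq\gamma_p(1,\xi_1\rho)^{-1}\gamma_p(1,\xi_2\rho)^{-1},\qquad
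e^-(\rho)\coloneqq\gamma_p(0,\xi_1\rho)^{-1},
\]
where $\gamma_p$ is Tate's gamma factor for the additive character $p^{-n}\mapsto e^{2\pi i/p^n}$. These numbers are finite, because $\xi_1\rho(p)/p$, $\xi_2\rho(p)/p$ and $\xi_1\rho(p)$ have negative valuation.

Let $S$ be a finite set of primes different from $p$, containing every such prime at which $K$ or $\pi$ ramifies. We write $L^S$ for an $L$-function without its factors at $S\cup\{p,\infty\}$. A finite order character $\eta$ of $\Z_p^\times$ is regarded as a Dirichlet character, and $\eta_p$ is its local component at $p$. We first fix the normalization of the functions over $\Q$.

\begin{lmm}[cf. Section \ref{3.1}]\label{lmm:LW}
There are $\Omega^+,\Omega^-\in\CC^\times$ and measures $L_p^+(\pi)$, $L_p^-(\pi\otimes\varepsilon)$ on $\Z_p^\times$ such that
\[
L_p^+(\pi,\eta)=e^+(\eta_p)\frac{L^S(1,\pi\otimes\eta)}{\Omega^+}\in\Qb,\qquad
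L_p^-(\pi\otimes\varepsilon,\chi)=e^-(\chi_p)\frac{L^S(0,\pi\otimes\varepsilon\chi)}{\Omega^-}\in\Qb
\]
for all finite order characters with $\eta(-1)=\delta$ and $\chi(-1)=-\delta$.
\end{lmm}

Up to normalization and the Euler factors at $S$, these are the right-half and left-half $p$-adic $L$-functions of Loeffler--Williams \cite{LW}. We fix any periods $\Omega^\pm$ as in the lemma.

Next, let $\cG$ be the ray class group of $K$ modulo $p^\infty$ and $\Nm\colon\cG\to\Z_p^\times$ the norm. A continuous character $\Psi\colon\cG\to\CC_p^\times$ has \emph{type $(1,0)$} if $\Psi((\alpha))=\alpha$ for all $\alpha$ congruent to $1$ modulo some fixed power of $p$. It then defines a complex Hecke character, with local components $\Psi_\p,\Psi_{\pb}$ on $\Q_p^\times$, and $s=1$ is the center of $L(s,\pi_K\otimes\Psi)$.

Choose $\Omega\in\CC^\times$ such that the elliptic curve $\CC/O_K$, with the differential $\Omega\,dz$, is defined over $\Qb$. It acquires good ordinary reduction at our place above $p$, and the torsion subgroup of its formal group is $\bigcup_r\p^{-r}/O_K$. There is a unique isomorphism $T$ from this formal group to $\widehat{\mathbb G}_m$ with
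\[
T(P)=\exp\bigl(2\pi i\,\mathrm{Tr}_{K/\Q}(P/\sqrt{-D})\bigr)\qquad(P\in\p^{-r}/O_K,\ r\ge1).
\]
The $p$-adic period $\Omega_p\in\CC_p^\times$ is defined by $\Omega\,dz=\Omega_p\,dT/T$.

\begin{prp}[cf. Section \ref{3.1}]\label{prp:exist}
There is a unique measure $L_p(\pi_K)$ on $\cG$ such that, for every $\Psi$ of type $(1,0)$,
\[
\frac{L_p(\pi_K,\Psi)}{\Omega_p}=
e^+(\Psi_{\pb})\,e^-(\Psi_\p|\cdot|_p)\,
\frac{2\pi i\,L^S(1,\pi_K\otimes\Psi)}{\Omega\,\Omega^+\Omega^-}\in\Qb
\]
if $\Psi_{\pb}(-1)=\delta$, and $L_p(\pi_K,\Psi)=0$ otherwise.
\end{prp}

Our main result is the following formula, in which $\cyc$ is the identity character of $\Z_p^\times$.

\begin{thm}\label{thm:main}
For every continuous character $\eta\colon\Z_p^\times\to\CC_p^\times$ with $\eta(-1)=\delta$, we have
\[
L_p(\pi_K,\eta\circ\Nm)=\frac{\sqrt{-D}}{2}\cdot L_p^+(\pi,\eta)\cdot L_p^-(\pi\otimes\varepsilon,\eta\cdot\cyc^{-1}).
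\]
\end{thm}

\begin{rmk}\,
\begin{enumerate}
\item The sign conditions lose nothing: replacing $\pi$ by $\pi\otimes\varepsilon$ reverses $\delta$ and preserves $\pi_K$. The omitted Euler factors are the same on both sides and are non-zero-divisors, so they can be divided out.
\item The two factors on the right are never critical at the same point. If $\eta$ is a finite order character times $\cyc^j$, the first is critical for $-k\le j\le0$ and the second for $1\le j\le k+1$.
\item Januszewski \cite{Ja} constructs $p$-adic $L$-functions for $\GL_{n+1}\times\GL_n$ in Hida families localized at non-Eisenstein maximal ideals. The families of theta series needed for Theorem \ref{thm:main} are residually Eisenstein, so we give a direct construction.
\end{enumerate}
\end{rmk}

We record two consequences. The first concerns values at finite order characters.

\begin{cor}\label{cor:zero}
If $\eta$ has finite order and $\eta(-1)=\delta$, then $L_p(\pi_K,\eta\circ\Nm)$ is an algebraic multiple of $L_p^-(\pi\otimes\varepsilon,\eta\cdot\cyc^{-1})$. It vanishes if $\xi_2\eta_p$ is trivial. In particular, $L_p(\pi_K)$ vanishes at the trivial character when $\pi$ is the adjoint lift of a $p$-ordinary non-CM newform of weight $k+2$ and level prime to $p$.
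\end{cor}

The second concerns complex central values. Let $\Gamma\cong\Z_p^2$ be the maximal torsion-free quotient of $\cG$, and $\Psi_0$ a character of type $(1,0)$ which factors through $\Gamma$.

\begin{cor}\label{cor:nv}
Among the $p^{2n}$ characters $\chi$ of $\Gamma/\Gamma^{p^n}$, only $O(np^n)$ satisfy $L(1,\pi_K\otimes\Psi_0\chi)=0$.
\end{cor}

This includes $k=0$, where only central values are interpolated. In that case one cannot prove that the measure is nonzero by evaluating it at a non-central critical point.

The proof of Theorem \ref{thm:main} has two parts. First, we compare the modular symbols of weight two theta series of $K$ with those of weight two Eisenstein series. Both vary in $p$-adic families, and we show that the families are proportional at weight one (Theorem \ref{thm:symbol}). This rests on an identity between elliptic and cyclotomic units, detected by the complex logarithm as in the work of Gross \cite{Gr} and Kersey \cite{Ke}. It is an additive form of Gross's theorem; for closely related factorizations for $\GL_2$, including work of Shih--Wang, see Polo--Rivero \cite{PR}. The meeting of these families at weight one is also central to \cite{BDP, BDV}. Secondly, at each level we construct a single $p$-integral homology class on the modular curve which computes the central value of $\pi\times g$ for all the theta series and Eisenstein series $g$ at once (Proposition \ref{prp:cycle}). Congruences between the two families of symbols then become congruences between $L$-values. No motivic classes for $\pi$ are required.

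Sections \ref{2.1} and \ref{2.2} contain the first part, and Section \ref{2.3} the second. We combine them in Section \ref{3.1} and deduce the corollaries in Section \ref{3.2}.

\subsection*{Notation.}
\begin{itemize}
\item $R\subset\CC_p$ is the ring of integers of a sufficiently large finite extension of the completion of $\Q_p^{\mathrm{ur}}$. A measure on a profinite abelian group $Z$ is an element $\mu$ of $R[[Z]]\otimes\Q$. It is \emph{integral} if it lies in $R[[Z]]$. We write $\mu(h)=\int h\,d\mu$.
\item Idele class characters send a uniformizer at an unramified prime $\mathfrak l$ to the value of the ideal character at $\mathfrak l$. Thus $\eta_p(p)=1$ and $\eta_p|_{\Z_p^\times}=\eta^{-1}$.
\item $w=|O_K^\times|$, which is prime to $p$. The function $B_1$ has period one, with $B_1(0)=0$ and $B_1(y)=y-\frac12$ for $0<y<1$. Values of Dirichlet series are defined by analytic continuation.
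\end{itemize}

\section{Preliminaries}\label{2}

\subsection{An identity between units}\label{2.1}

For a lattice $L\subset\CC$, let $\wp_L,\zeta_L,\sigma_L$ be the Weierstrass functions, $\Delta(L)$ the discriminant and $H_L$ the $\R$-linear extension of the quasi-period map. Put $A(L)=\mathrm{area}(\CC/L)/\pi$ and
\begin{gather*}
\Theta(z,L)=\Delta(L)e^{-6zH_L(z)}\sigma_L(z)^{12},\qquad E_1(z,L)=\zeta_L(z)-H_L(z),\\
\langle\alpha,z\rangle_L=\exp\bigl((\alpha\bar z-\bar\alpha z)/A(L)\bigr).
\end{gather*}
For $t\notin L$, Kronecker's formulas \cite[Chapter VIII]{We} state that
\begin{equation}\label{eq:kron}
\sum_{0\ne\alpha\in L}\frac{\langle\alpha,t\rangle_L}{|\alpha|^{2s}}\bigg|_{s=1}=-\frac{\log|\Theta(t,L)|}{6A(L)},\qquad
\sum_{0\ne\alpha\in L}\frac{\langle\alpha,t\rangle_L\,\bar\alpha}{|\alpha|^{2s}}\bigg|_{s=1}=E_1(t,L).
\end{equation}
Omitting $L$, the addition formula for $\sigma_L$ gives
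\begin{align}
\Theta(z+t)\Theta(z-t)&=\Delta^{-2}\Theta(z)^2\Theta(t)^2(\wp(z)-\wp(t))^{12},\label{eq:add1}\\
E_1(z+t)+E_1(z-t)-2E_1(z)&=\wp'(z)/(\wp(z)-\wp(t)).\label{eq:add2}
\end{align}
We have $\Theta(cz,cL)=\Theta(z,L)$ and $\overline{\Theta(z,L)}=\Theta(\bar z,\bar L)$. If $L$ is a fractional ideal of $K$ and $t\in K\setminus L$, then $\Theta(t,L)\in\Qb^\times$. Up to roots of unity, this value depends only on $t\bmod L$ and satisfies
\begin{equation}\label{eq:dist}
\prod_{P\in L'/L}\Theta(t+P,L)=\Theta(t,L')\qquad(L\subset L',\ t\notin L');
\end{equation}
see \cite[Chapters 2 and 11]{KL}.

Let $x\in\Q$, and suppose that $dx\in\Z$ for a positive integer $d$ prime to $Dp$. Put $s_x(n)=e^{2\pi inx}-e^{-2\pi inx}$. For a fractional ideal $\fb$, we consider the following even functions on $\Z/Dd\Z$ and $\fb/d\fb$, together with their Fourier expansions:
\begin{align*}
f_x(n)&\coloneqq\varepsilon(n)B_1(nx)=\sum_{\zeta^{Dd}=1}\hat f_x(\zeta)\zeta^n,\\
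\phi_{\fb,x}(\alpha)&\coloneqq s_x(\Nm\alpha/\Nm\fb)=\sum_{t\in d^{-1}\fb/\fb}b_{\fb,x}(t)\langle\alpha,t\rangle_\fb.
\end{align*}
Since $(D,d)=1$, we have $\hat f_x(1)=0$. There is also an element of $O_K$ of norm $-1$ modulo $d$, and multiplication by it changes the sign of $\phi_{\fb,x}$. Together with $\phi_{\fb,x}(0)=0$, this gives
\begin{equation}\label{eq:b}
b_{\fb,x}(0)=0,\qquad\sum_tb_{\fb,x}(t)=0,\qquad b_{\fb,x}(-t)=b_{\fb,x}(t).
\end{equation}

\begin{dfn}
In $\Qb\otimes_\Z\Qb^\times$, written additively, we define
\[
u^{\cyc}(x)\coloneqq\sum_{\zeta\ne1}\hat f_x(\zeta)\otimes(1-\zeta),\qquad
u^{\el}(x)\coloneqq\frac1{12}\sum_{\fb}\sum_{t\ne0}b_{\fb,x}(t)\otimes\Theta(t,\fb).
\]
Here $\fb$ runs over representatives of the ideal classes; the inner sum depends only on the class. We extend $\log|\cdot|$ and Iwasawa's $\log_p$ to $\Qb$-linear maps on $\Qb\otimes\Qb^\times$.
\end{dfn}

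\begin{lmm}\label{lmm:units}
We have $u^{\el}(x)=-\frac{w\sqrt{-D}}{2}\,u^{\cyc}(x)$.
\end{lmm}

\begin{proof}
Let complex conjugation act on the second tensor factor only. It fixes $u^{\cyc}(x)$, since roots of unity are killed in the tensor product. It fixes $u^{\el}(x)$, since $b_{\bar\fb,x}(\bar t)=b_{\fb,x}(-t)=b_{\fb,x}(t)$. Hence both elements lie in $\Qb\otimes(\Qb\cap\R_{>0})$. The map $\log|\cdot|$ is injective on this space by Baker's theorem that $\Q$-linearly independent logarithms of algebraic numbers are $\Qb$-linearly independent \cite[Theorem 2.1]{Ba}.

Since $A(\fb)=\Nm\fb\sqrt D/2\pi$, formula \eqref{eq:kron} gives
\[
\log|u^{\el}(x)|=-\frac{w\sqrt D}{4\pi}\sum_{0\neq\fa\subset O_K}\frac{s_x(\Nm\fa)}{\Nm\fa^s}\bigg|_{s=1}.
\]
The number of ideals of norm $l$ is $\sum_{n\mid l}\varepsilon(n)$, and
\begin{equation}\label{eq:saw}
\sum_{m\ge1}s_x(nm)m^{-s}\big|_{s=1}=-2\pi iB_1(nx).
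\end{equation}
The series $\sum\varepsilon(n)n^{-s}$ over any residue class modulo $d$ is holomorphic at $s=1$. Splitting into these classes, we obtain
\[
\sum_\fa\frac{s_x(\Nm\fa)}{\Nm\fa^s}\bigg|_{s=1}=-2\pi i\sum_{n\ge1}\frac{f_x(n)}n=2\pi i\log|u^{\cyc}(x)|,
\]
where the last equality uses $\hat f_x(\zeta)=\hat f_x(\zeta^{-1})$. The assertion follows.
\end{proof}

\subsection{Two families of modular symbols}\label{2.2}

Let $\cG_\p$ be the ray class group of $K$ modulo $\p^\infty$. We consider two families of weight two forms $g_z=\sum a_n(g_z)q^n$. Each is indexed by certain characters $z$ of a profinite group $Z$, which we call \emph{classical}.
\begin{itemize}
\item[(CM)] $Z=\cG_\p$. The classical characters are those $\psi$ of type $(1,0)$, and
\[
g_\psi=\sum_{(\fa,\p)=1}\psi(\fa)q^{\Nm\fa}.
\]
\item[(Eis)] $Z=\Z_p^\times/\{\pm1\}$. The classical characters are $\kappa=\nu\cdot\cyc$ with $\nu$ odd of finite order, and
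\[
g_\kappa=\tfrac12L(-1,\varepsilon\nu)+\sum_{n,m\ge1}\varepsilon\nu(n)\,n\,q^{nm}.
\]
\end{itemize}
In both cases the classical characters form a coset of the group of finite order characters. Also $a_p(g_z)=z(\tau)$, where $\tau\in Z$ is the class of $\pb$ in the first case and $\tau=1$ in the second. We say that $g_z$ has \emph{level $r$} if the conductor of $\psi$ divides $\p^r$, respectively that of $\nu$ divides $p^r$. It is then modular for $\Gamma_1(Dp^r)$. Both conductors are nontrivial, because of the unit $-1$.

Let $J=\diag(-1,1)$. For $g$ of level $r$ and $\gamma\in\Gamma_1(Dp^r)$, put
\[
c_g(\gamma)\coloneqq2\pi i\int_{z_0}^{\gamma z_0}g(z)\,dz-2\pi i\int_{z_0}^{J\gamma Jz_0}g(z)\,dz,
\]
where $z_0$ is any point of the upper half-plane. The denominator of $x=\gamma(0)$ is prime to $Dp$, and we claim that
\begin{equation}\label{eq:period}
c_g(\gamma)=4\pi i\,a_0(g)x+\sum_{n\ge1}a_n(g)s_x(n)n^{-s}\big|_{s=1}.
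\end{equation}
Indeed, $g_\psi$ is cuspidal, and $g_\kappa$ vanishes at every cusp whose denominator is prime to $p$. So the primitive $G(z)=2\pi ia_0z+\sum_{n\ge1} a_nq^n/n$ has limits at $0$ and $\pm x$, and $c_g(\gamma)=G(x)-G(-x)$. The limit of $\sum a_ns_x(n)n^{-1}e^{-2\pi ny}$ as $y\to0$ is the residue at $0$ of its Mellin transform, which is the second term of \eqref{eq:period}.

\begin{thm}\label{thm:symbol}
For each $\gamma\in\Gamma_1(Dp)$ there are integral measures $\mu_\gamma^{\CM}$ on $\cG_\p$ and $\mu_\gamma^{\Eis}$ on $\Z_p^\times/\{\pm1\}$, with $R$ independent of $\gamma$, such that the following hold.
\begin{enumerate}
\item If $\gamma\in\Gamma_1(Dp^r)$ and $g_\psi,g_\kappa$ have level $r$, then
\[
\frac{\mu_\gamma^{\CM}(\psi)}{\Omega_p}=\frac{c_{g_\psi}(\gamma)}\Omega\in\Qb,\qquad
\mu_\gamma^{\Eis}(\kappa)=\frac{c_{g_\kappa}(\gamma)}{2\pi i}\in\Qb.
\]
\item At the trivial character, $\mu_\gamma^{\CM}(1)=\frac{\sqrt{-D}}2\,\mu_\gamma^{\Eis}(1)$.
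\end{enumerate}
\end{thm}

\begin{proof}
Put $x=\gamma(0)$. We use the following standard fact. If $F(T)$ is analytic on $|T-1|<1$ and $T\,dF/dT=\int_{\Z_p}T^y\,dm(y)$ for a measure $m$, then
\begin{equation}\label{eq:prim}
\int_{\Z_p^\times}y^{-1}dm(y)=F(1)-\frac1p\sum_{\omega^p=1}F(\omega).
\end{equation}
To see this, note that $\int_{\Z_p^\times}y^{-1}T^y\,dm$ and $F(T)-p^{-1}\sum F(\omega T)$ have the same derivative, and both sum to zero over the $p$-th roots of unity.

\smallskip
\emph{The Eisenstein family.} For a root of unity $\zeta\ne1$ of order prime to $p$, let $m_\zeta$ be the integral measure with $\int T^ydm_\zeta=\zeta T/(1-\zeta T)$. For $f=\sum_{\zeta\ne1}\hat f(\zeta)\zeta^n$, put $m_f=\sum\hat f(\zeta)m_\zeta$. For locally constant $h$ and $j\ge0$, we have
\[
\int h(y)y^j\,dm_f=\sum_{n\ge1}h(n)f(n)n^{-s}\big|_{s=-j}.
\]
Define $\mu_\gamma^{\Eis}$ by
\[
\mu_\gamma^{\Eis}(h)=x\int_{\Z_p^\times}h(y)\,dm_\varepsilon-\int_{\Z_p^\times}h(y)y^{-1}\,dm_{f_x}.
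\]
By \eqref{eq:period} and \eqref{eq:saw},
\[
\frac{c_{g_\kappa}(\gamma)}{2\pi i}=xL(-1,\varepsilon\nu)-\sum_{n\ge1}\nu(n)f_x(n)n^{-s}\big|_{s=0},
\]
which proves (1) for this family. Since $\varepsilon(p)=1$, we have $m_\varepsilon(\Z_p^\times)=(1-\varepsilon(p))L(0,\varepsilon)=0$ and $\hat f_{px}(\zeta^p)=\hat f_x(\zeta)$. Applying \eqref{eq:prim} to $F=-\log_p(1-\zeta T)$, we get
\begin{equation}\label{eq:eis1}
\mu_\gamma^{\Eis}(1)=\log_pu^{\cyc}(x)-p^{-1}\log_pu^{\cyc}(px).
\end{equation}

\smallskip
\emph{The CM family.} We use the usual construction of measures from the formal group (cf. \cite[Chapter II]{dS}). Choose the representatives $\fb$ to be integral and prime to $p$. The isogeny $\CC/\fb\to\CC/O_K$ is an isomorphism on formal groups. Let $T_\fb$ be the pullback of $T^{1/\Nm\fb}$. For $\alpha\in\fb$ and $P\in\p^{-r}\fb/\fb$, the definitions give
\begin{equation}\label{eq:T}
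\langle\alpha,P\rangle_\fb=\exp\Bigl(-2\pi i\,\mathrm{Tr}_{K/\Q}\frac{\bar\alpha P}{\Nm\fb\sqrt{-D}}\Bigr)=T_\fb(P)^{-\bar\alpha},\qquad
T_\fb\frac d{dT_\fb}=\Nm\fb\,\frac{\Omega_p}\Omega\frac d{dz},
\end{equation}
where $\bar\alpha$ is viewed in $O_{K,\p}=\Z_p$. Let $X$ be the first coordinate on a Weierstrass model of $\CC/\fb$ over a number field, with good reduction at our place. It is an affine function of $\wp_\fb$. Write $b=b_{\fb,x}$, and consider on the formal group
\[
F_\fb(z)=\frac12\sum_{t\ne0}b(t)\log_p\Bigl(1-\frac{X(t)}{X(z)}\Bigr).
\]
As the points $t$ have order prime to $p$, both $X(t)$ and $b(t)$ lie in a ring $R$ independent of $x$, and $1-X(t)/X(z)$ is a unit of $R[[T_\fb-1]]$. Hence $T_\fb\,dF_\fb/dT_\fb=\int T_\fb^y\,dm_\fb(y)$ for an integral measure $m_\fb$.

By \eqref{eq:add2} and \eqref{eq:b}, $dF_\fb/dz$ is the elliptic function $\sum_tb(t)E_1(z+t,\fb)$. Evaluate it at $P$, apply \eqref{eq:kron} and \eqref{eq:T}, and replace $\alpha$ by $-\alpha$. We obtain
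\begin{equation}\label{eq:mb}
\frac1{\Omega_p}\int h\,dm_\fb=-\frac{\Nm\fb}\Omega\sum_{0\ne\alpha\in\fb}\frac{\phi_{\fb,x}(\alpha)h(\bar\alpha)\bar\alpha}{|\alpha|^{2s}}\bigg|_{s=1}\in\Qb
\end{equation}
for $h(y)=T_\fb(P)^y$, and therefore for every locally constant $h\colon\Z_p\to\Qb$.

Let $[\,\cdot\,]\colon\Z_p^\times\to\cG_\p$ be the continuous homomorphism sending $\alpha\in O_K\setminus\p$ to the class of $(\alpha)$. Define
\[
\mu_\gamma^{\CM}(h)=-\frac1w\sum_\fb\int_{\Z_p^\times}h([y]\,\bar\fb^{-1})\,y^{-1}dm_\fb(y).
\]
For classical $\psi$, the function $\psi([y])y^{-1}$ is locally constant. Every integral ideal prime to $\p$ can be written in exactly $w$ ways as $\bar\alpha\bar\fb^{-1}$, with $\alpha\in\fb$ and $\bar\alpha\notin\p$. So (1) follows from \eqref{eq:mb} and \eqref{eq:period}.

\smallskip
\emph{The trivial character.} By \eqref{eq:add1} and \eqref{eq:b}, for $P\in\p^{-1}\fb/\fb$ we have
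\[
F_\fb(P)=\frac1{12}\sum_{t\ne0}b(t)\log_p\frac{\Theta(P+t,\fb)}{\Theta(t,\fb)},
\]
both sides being zero for $P=0$. Thus \eqref{eq:prim} and \eqref{eq:dist} give
\[
\int_{\Z_p^\times}y^{-1}dm_\fb=\frac1{12}\sum_{t\ne0}b(t)\Bigl(\log_p\Theta(t,\fb)-\frac1p\log_p\Theta(t,\p^{-1}\fb)\Bigr).
\]
Now $\Theta(t,\p^{-1}\fb)=\Theta(pt,\pb\fb)$. The restriction of $\phi_{\fb,x}$ to $\pb\fb$ is $\phi_{\pb\fb,px}$, and $\langle\alpha,t\rangle_\fb=\langle\alpha,pt\rangle_{\pb\fb}$. Hence $b_{\fb,x}(t)=b_{\pb\fb,px}(pt)$ under the bijection $t\mapsto pt$ between the groups of $d$-torsion points. Summing over $\fb$, we find
\[
\mu_\gamma^{\CM}(1)=-\frac1w\bigl(\log_pu^{\el}(x)-p^{-1}\log_pu^{\el}(px)\bigr).
\]
Assertion (2) follows from Lemma \ref{lmm:units} and \eqref{eq:eis1}.
\end{proof}

\subsection{Rankin--Selberg integrals and homology classes}\label{2.3}

We embed $\GL_2$ in $\GL_3$ by $h\mapsto\diag(h,1)$. Let $N_n$ and $\bar B_n$ be the upper unipotent and lower triangular subgroups of $\GL_n$. Let $\mathbf e$ be the character of $\A/\Q$ with $\mathbf e_\infty(y)=e^{2\pi iy}$. Whittaker models are taken with respect to $\mathbf e$ on $\GL_2$ and $\mathbf e^{-1}$ on $\GL_3$. For a vector $f$ in a principal series, $W_f$ denotes the Whittaker function given by the Jacquet integral over $N_n$. In this subsection $f$ always denotes such a vector.

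We start with a local computation, using the open orbit as in \cite{KMS, Lo, LW}. For $r\ge0$, let $f_r\in I(\xi_1,\xi_2,\xi_3)$ be the function equal to $1$ on
\[
N(r)=\{n\in N_3(\Z_p): n_{12},n_{23}\in p^r\Z_p,\ n_{13}\in p^{2r}\Z_p\}
\]
and supported on $\bar B_3N(r)$. For characters $\xi_1',\xi_2'$, define $f_r'\in I(\xi_1',\xi_2')$ in the same way using $N_2(p^r\Z_p)$. Put
\[
z_3=\begin{pmatrix}1&2&1\\0&1&0\\0&0&1\end{pmatrix},\quad
z_2=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
t_3=\diag(p^2,p,1),\quad t_2=\diag(p,1).
\]
With $\lambda=p^2\xi_1(p)^2\xi_2(p)$, we have
\begin{equation}\label{eq:scale}
t_3^rf_0=\lambda^rf_r,\qquad t_2^rf_0'=(p^{1/2}\xi_1'(p))^rf_r',\qquad v_p(\lambda)=-2k.
\end{equation}
Let $C_r\subset\GL_3(\Z_p)$ be the group of matrices congruent to $1$ modulo $p^r$ whose $(1,3)$ entry is divisible by $p^{2r}$, and put $U_r=\GL_2(\Q_p)\cap z_3^{-1}C_rz_3$.

\begin{lmm}\label{lmm:local}
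Suppose that $r\ge1$ and that all $\xi_i,\xi_j'$ are trivial on $1+p^r\Z_p$. For $f=z_3^{-1}f_r$ and $f'=z_2^{-1}f_r'$, we have
\[
\int_{N_2\backslash\GL_2(\Q_p)}W_f(h)W_{f'}(h)|\det h|^{s-\frac12}dh
=\xi_2\xi_1'(-1)\,\mathrm{vol}(U_r)\prod_{i+j\le3}\gamma_p(s,\xi_i\xi_j')^{-1}.
\]
\end{lmm}

\begin{proof}
A theorem of Li--Liu--Su--Sun \cite[Theorem 1.6(b)]{LLSS} states that the left-hand side, multiplied by $\xi_2\xi_1'(-1)\prod_{i+j\le3}\gamma_p(s,\xi_i\xi_j')$, equals
\begin{equation}\label{eq:open}
\int_{\GL_2(\Q_p)}f(z_3h)f'(z_2h)|\det h|^{s-\frac12}dh.
\end{equation}
Their theorem applies for $s$ in a vertical strip, which is nonempty when the characters are close to unitary. It therefore suffices to show that \eqref{eq:open} equals $\mathrm{vol}(U_r)$. The general case then follows by analytic continuation, first in $s$ and then in the unramified twists of the characters, of which $f$ and $f'$ are standard sections.

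Suppose that the integrand is nonzero at $h$. Then $z_3h=\bar by$ with $\bar b\in\bar B_3$ and $y\equiv z_3\bmod p^r$. Comparing the first rows, and the last columns of the inverses, we get
\[
(1,2)h\equiv(1,2),\qquad h^{-1}\binom10\equiv\binom10\pmod{p^r}.
\]
Similarly $(1,1)h=cv$ with $c\in\Q_p^\times$ and $v\equiv(1,1)$. Multiplying by $h^{-1}\binom10$ shows that $c\equiv1$. Since $(1,2)$ and $(1,1)$ form a basis of $\Z^2$, we conclude that $h\equiv1\bmod p^r$. For such $h$, we have $f'(z_2h)=1$. Moreover $f(z_3h)=f_r(z_3hz_3^{-1})$ is $1$ if $h\in U_r$ and $0$ otherwise. This proves the lemma.
\end{proof}

Let $g$ be a member of level $r$ of either family. Let $\varphi_g$ be the associated automorphic form with unitary central character, invariant under the matrices in $\GL_2(\widehat\Z)$ with last row $(0,1)$ modulo $Dp^r$. Its Whittaker function is factorizable, and we normalize the finite components to be $1$ at the identity. The representation at $p$ is the irreducible principal series $I(\rho_1|\cdot|^{1/2},\rho_2|\cdot|^{-1/2})$, where
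\[
(\rho_1,\rho_2)=(\psi_{\pb},\psi_\p|\cdot|_p)\ \text{ for }g_\psi,\qquad(\rho_1,\rho_2)=(1,\nu_p)\ \text{ for }g_\kappa.
\]
Here $\rho_1$ is unramified and $\rho_1(p)=a_p(g)$. The Whittaker function at $p$ is $W_{f_0'}$, since both take the value $\rho_1(y)|y|\mathbf 1_{\Z_p}(y)$ at $\diag(y,1)$. For a finite order character $\eta$ of $\Z_p^\times$, put
\[
\cL(g,\eta)\coloneqq e^+(\rho_1\eta_p)e^-(\rho_2\eta_p)L^S(\tfrac12,\pi\times(\varphi_g\otimes\eta)).
\]
Comparison of Euler factors gives
\begin{equation}\label{eq:values}
L^S(\tfrac12,\pi\times(\varphi_g\otimes\eta))=
\begin{cases}
L^S(1,\pi_K\otimes\psi\cdot(\eta\circ\Nm))&\text{if }g=g_\psi,\\
L^S(1,\pi\otimes\eta)L^S(0,\pi\otimes\varepsilon\eta\nu)&\text{if }g=g_\kappa.
\end{cases}
\end{equation}
Fix $r_0\ge1$ such that the $\xi_i$ are trivial on $1+p^{r_0}\Z_p$.

\begin{prp}\label{prp:cycle}
There are a number field $E$ and $\Omega_\pi\in\CC^\times$ with the following property. For each $r\ge r_0$, there are finitely many triples $(n_j,y_j,\gamma_j)\in E\times\Z_p^\times\times\Gamma_1(Dp^r)$ with $v_p(n_j)\ge0$ such that
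\[
a_p(g)^r\,\frac{\cL(g,\eta)}{\Omega_\pi}=\sum_jn_j\,\eta(y_j)\,c_g(\gamma_j)
\]
for every $g$ of level $r$ in either family and every character $\eta$ modulo $p^r$ with $\eta(-1)=\delta$.
\end{prp}

\begin{proof}
\emph{Step 1: the cohomological integral.} Let $V$ be the representation of $\GL_{3/\Q}$ of highest weight $(k,0,-k)$. By the branching law it has a nonzero $\GL_2$-invariant linear form $\mathrm{br}$. For neat levels $U\subset\cK$, the natural map
\[
Y(U)=\GL_2(\Q)\backslash\GL_2(\A)/U\,\mathrm{SO}(2)\longrightarrow X(\cK)=\GL_3(\Q)\backslash\GL_3(\A)/\cK\,\mathrm{SO}(3)\R_{>0}
\]
is proper. The source is the product of a modular curve with $\R_{>0}$. We use the following known facts; see \cite{Ma98, LW} for this setting.
\begin{enumerate}
\item[(a)] A generator of the line $H^2(\mathfrak{gl}_3,\mathrm{SO}(3)\R_{>0};\pi_\infty\otimes V)$ attaches to each $\cK$-invariant Whittaker function $W$ of $\pi_f$ a closed, rapidly decreasing $V$-valued form $\omega_W$. This is equivariant for $\GL_3(\A_f)$. The form defines a class in $H^2_c(X(\cK),V_\CC)$, and cup products with closed forms of moderate growth are computed by integration \cite{Bo}. The generator can be scaled so that every $\Qb$-valued $W$ gives a class defined over $\Qb$ \cite[\S3]{Cl}, \cite[\S3]{Ma05}.
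\item[(b)] Let $\omega'$ be the $1$-form of a $U$-invariant holomorphic form of weight two, with finite Whittaker function $W'$. Unfolding the Rankin--Selberg integral, which uses only the cuspidality of $\pi$, gives
\[
\int_{Y(U)}\mathrm{br}(\omega_W)\wedge\omega'=\frac{Z_\infty}{\mathrm{vol}(U)}\int_{N_2(\A_f)\backslash\GL_2(\A_f)}W(h)W'(h)|\det h|^{s-\frac12}dh\,\bigg|_{s=\frac12}.
\]
The constant $Z_\infty$ is nonzero by \cite{KS, Su}.
\end{enumerate}
All the forms $\varphi_g\otimes\eta$ have the same archimedean Whittaker function, which is supported on the matrices of positive determinant. So $Z_\infty$ is the same for all of them, whether $g$ is cuspidal or Eisenstein.

\smallskip
\emph{Step 2: test vectors.} Define $W=\prod W_\ell$ as follows. At $p$ take $W_{f_0}$; it belongs to the Whittaker model of $\pi_p$ by Definition \ref{dfn:ord} and the uniqueness of Whittaker functionals. Outside $S\cup\{p\}$ take the normalized spherical function. For $\ell\in S$, let $U_\ell^0$ be the principal congruence subgroup of $\GL_2(\Z_\ell)$ modulo $\ell D$. Restriction to $\GL_2(\Q_\ell)$ is injective on the Whittaker model, and its image contains all smooth $N_2$-equivariant functions of compact support modulo $N_2$ (see \cite{Co}). Take the $W_\ell$ whose restriction is $1$ on $U_\ell^0$ and is supported on $N_2U_\ell^0$. All these functions are fixed by $\mathrm{Aut}(\CC/\Qb)$, so $W$ is $\Qb$-valued.

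Let $\cK=\prod\cK_\ell\subset\GL_3(\widehat\Z)$ be a neat subgroup fixing $W$, chosen as follows: $\cK_p$ is the stabilizer of $f_0$ in $\GL_3(\Z_p)$, the groups at $S$ are sufficiently deep principal congruence subgroups, and the others are maximal. Put
\[
A_r=z_3^{-1}t_3^r,\qquad A_r'=z_2^{-1}t_2^r,\qquad U=U_r\times\prod_{\ell\ne p}(\cK_\ell\cap\GL_2(\Z_\ell)),
\]
where $A_r$ and $A_r'$ are placed at $p$. The group $C_r$ fixes $f_r$, and $t_3^{-r}C_rt_3^r\subset\GL_3(\Z_p)$. Hence $U\subset A_r\cK A_r^{-1}$. Likewise $A_r'^{-1}UA_r'$ is contained in
\[
U'=\{h\in\GL_2(\widehat\Z):(0,1)h\equiv(0,1)\bmod Dp^r,\ \det h\equiv1\bmod p^r\}.
\]
Let $\beta_r$ be the restriction of $\mathrm{br}(\omega_{A_rW})$ to $Y(U)$. Let $\omega_{g,\eta}$ be the $1$-form of $\varphi_g\otimes\eta$ on $Y(U')$, and $q_r\colon Y(U)\to Y(U')$ the right translation by $A_r'$.

Apply (b) to these forms. The local integrals at $S$ are nonzero constants, and the unramified ones give the $L$-function. At $p$ we use \eqref{eq:scale} and Lemma \ref{lmm:local} with $\xi_1'=\rho_1\eta_p|\cdot|^{1/2}$ and $\xi_2'=\rho_2\eta_p|\cdot|^{-1/2}$. The volume of $U_r$ cancels, and $\xi_2\xi_1'(-1)=\xi_2(-1)\delta$ is constant. Thus
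\begin{equation}\label{eq:global}
\int_{Y(U)}\beta_r\wedge q_r^*\omega_{g,\eta}=C\,\lambda^ra_p(g)^r\cL(g,\eta),
\end{equation}
with $C\ne0$ independent of $r$, $g$ and $\eta$.

\smallskip
\emph{Step 3: denominators.} Choose an integral model of the algebraic representation $V$ on which $\mathrm{br}$ is integral, and let $M\subset V\otimes\A_f$ be the resulting lattice. It defines a local system whose fiber over a point with finite part $h$ is $V\cap hM$. By (a), there are a number field $E\ni\lambda$ and an integer $n_0\ge1$ such that the class of $n_0\omega_W$ comes from $H^2_c(X(\cK),M)\otimes O_E$.

After translation by $A_r$, this class is integral for the lattice $A_rM$. The eigenvalues of $t_3$ on the weight spaces of $V$ are powers $p^j$ with $j\ge-2k$, so $A_rM\subset p^{-2kr}M$. Since $\mathrm{br}$ is $\GL_2$-invariant, the class of $n_0p^{2kr}\beta_r$ comes from $H^2_c(Y(U),O_E)$. By \eqref{eq:scale}, $p^{2k}\lambda$ is a unit at our place. The Poincar\'e dual of $n_0\lambda^{-r}\beta_r$, pushed forward by $q_r$, is therefore a $1$-cycle on $Y(U')$ with coefficients $n_j\in E$ satisfying $v_p(n_j)\ge0$.

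The components of $Y(U')$ are represented by $\diag(y^{-1},1)$ with $y\in\Z_p^\times/(1+p^r\Z_p)$. Each has fundamental group $\Gamma_1(Dp^r)$, and on it $\omega_{g,\eta}=\eta(y)\,2\pi i\,g(z)dz$. We write our cycle as $\sum_jn_j(y_j,\gamma_j)$. It does not depend on $g$ or $\eta$.

\smallskip
\emph{Step 4: the sign.} Right translation by $J\in\GL_2(\R)$ commutes with $q_r$ and reverses the orientation of $Y(U)$. Since $-\diag(-1,1,1)\in\mathrm{SO}(3)$, we have $J^*\beta_r=\delta\beta_r$. Replacing $\omega_{g,\eta}$ by $\omega_{g,\eta}-\delta J^*\omega_{g,\eta}$ therefore doubles the integral \eqref{eq:global}. On $Y(U')$, the map $J$ sends $(y,z)$ to $(-y,-\bar z)$. As $\eta(-1)=\delta$, the period of $\omega_{g,\eta}-\delta J^*\omega_{g,\eta}$ over $(y,\gamma)$ is $\eta(y)c_g(\gamma)$. Hence
\[
2n_0C\,a_p(g)^r\cL(g,\eta)=\sum_jn_j\eta(y_j)c_g(\gamma_j),
\]
and we take $\Omega_\pi=(2n_0C)^{-1}$.
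\end{proof}

\section{Properties of the $p$-adic $L$-functions}\label{3}

\subsection{Proof of the factorization formula}\label{3.1}

We enlarge $R$ so that its fraction field contains $E$ and the values of one classical character of each family. By Theorem \ref{thm:symbol} (1) and Proposition \ref{prp:cycle}, the numbers $\cL(g_\psi,\eta)/(\Omega\,\Omega_\pi)$ and $\cL(g_\kappa,\eta)/(2\pi i\,\Omega_\pi)$ are algebraic when $\eta(-1)=\delta$.

\begin{thm}\label{thm:measure}
There are integral measures $\bL^{\CM}$ on $\cG_\p\times\Z_p^\times$ and $\bL^{\Eis}$ on $(\Z_p^\times/\{\pm1\})\times\Z_p^\times$ such that, for classical $\psi,\kappa$ and $\eta$ of finite order,
\[
\bL^{\CM}(\psi,\eta)=\Omega_p\frac{\cL(g_\psi,\eta)}{\Omega\,\Omega_\pi},\qquad
\bL^{\Eis}(\kappa,\eta)=\frac{\cL(g_\kappa,\eta)}{2\pi i\,\Omega_\pi}
\]
if $\eta(-1)=\delta$, and both values are zero otherwise. For every continuous $\eta$, we have
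\[
\bL^{\CM}(1,\eta)=\frac{\sqrt{-D}}2\,\bL^{\Eis}(1,\eta).
\]
\end{thm}

\begin{proof}
Consider either family. The stated values define a linear form $\bL$ on the $\CC_p$-span $\mathcal A$ of the characters $z\otimes\eta$ of $Z\times\Z_p^\times$, with $z$ classical and $\eta$ of finite order. This span consists of the locally constant functions multiplied by one fixed classical character, so it is dense in the continuous functions.

Let $h\in\mathcal A$ satisfy $h(v,-y)=\delta h(v,y)$. For all large $r$, with the triples of Proposition \ref{prp:cycle} at level $r$, we have
\begin{equation}\label{eq:key}
\bL(h)=\sum_jn_j\int_Zh(\tau^{-r}v,y_j)\,d\mu_{\gamma_j}(v).
\end{equation}
Indeed, for $h=z\otimes\eta$ this is that proposition, combined with Theorem \ref{thm:symbol} (1) and $a_p(g_z)=z(\tau)$. Since $p$ is odd, projection to the $\delta$-part does not increase the supremum norm. So \eqref{eq:key} shows that $\bL$ has norm at most one and takes $R$-valued functions into $R$. It extends to an integral measure.

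Now fix $\eta$ of finite order with $\eta(-1)=\delta$, and $n\ge1$. For each family, choose a linear combination $h_0$ of classical characters with $h_0\equiv1\bmod p^n$ on $Z$. Take one $r$ for which \eqref{eq:key} holds for $h_0\otimes\eta$ in both families. Then
\[
\bL(1,\eta)\equiv\bL(h_0\otimes\eta)\equiv\sum_jn_j\eta(y_j)\mu_{\gamma_j}(1)\pmod{p^nO_{\CC_p}}.
\]
The triples $(n_j,y_j,\gamma_j)$ are the same for the two families. By Theorem \ref{thm:symbol} (2), the desired identity holds modulo $p^n$, and $n$ is arbitrary. Two measures on $\Z_p^\times$ which agree at all finite order characters are equal, so it holds for every continuous $\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmm:LW}]
For finite order characters with $\eta(-1)=\delta$ and $\chi(-1)=-\delta$, put
\[
l^+(\eta)=e^+(\eta_p)L^S(1,\pi\otimes\eta),\qquad l^-(\chi)=e^-(\chi_p)L^S(0,\pi\otimes\varepsilon\chi).
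\]
We first show that
\begin{equation}\label{eq:nonzero}
l^+(\eta)\ne0\quad\text{and}\quad l^-(\chi)\ne0\quad\text{when the conductors are large.}
\end{equation}
The completed $L$-function of a unitary cuspidal representation of $\GL_3$ is nonzero at $s=1$ by \cite{JS}, and hence at $s=0$ by the functional equation. With our signs, the archimedean factor is $\Gamma_\CC(s+k+1)\Gamma_\R(s+1)$ in both cases, which is finite at $0$ and $1$. The inverse Euler factor at $\ell\in S$ is a fixed nonzero polynomial in $\eta(\ell)$ or $\chi(\ell)$, and the order of this root of unity tends to infinity with the conductor. Finally, for large conductor the Euler factor at $p$ is $1$ and $e^\pm$ are products of inverse epsilon factors. This proves \eqref{eq:nonzero}.

The character $\nu=\chi/\eta$ is odd, so \eqref{eq:values} gives
\begin{equation}\label{eq:product}
\bL^{\Eis}(\cyc\cdot\chi/\eta,\eta)=\frac{l^+(\eta)l^-(\chi)}{2\pi i\,\Omega_\pi}\in\Qb.
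\end{equation}
By a change of variables, the left-hand side is the value at $(\eta,\chi)$ of a measure on $\Z_p^\times\times\Z_p^\times$. Fixing $\chi$ with $l^-(\chi)\ne0$ yields $L_p^+(\pi)$ and a period $\Omega^+$. Fixing $\eta$ with $l^+(\eta)\ne0$ yields $L_p^-(\pi\otimes\varepsilon)$ and a period $\Omega^-$.
\end{proof}

\begin{proof}[Proofs of Proposition \ref{prp:exist} and Theorem \ref{thm:main}]
For any periods as in Lemma \ref{lmm:LW}, the number $c=2\pi i\,\Omega_\pi/(\Omega^+\Omega^-)$ is algebraic by \eqref{eq:nonzero} and \eqref{eq:product}.

The projection and the norm identify $\cG$ with $\cG_\p\times\Z_p^\times$. Indeed, the kernel of the projection is the image of $O_{K,\pb}^\times$, which the norm maps isomorphically onto $\Z_p^\times$. The characters of type $(1,0)$ are thus exactly the $\Psi=\psi\cdot(\eta\circ\Nm)$ with $\psi$ classical and $\eta$ of finite order. They satisfy $\Psi_{\pb}(-1)=\eta(-1)$. By \eqref{eq:values}, the measure
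\[
L_p(\pi_K)\coloneqq c\,\bL^{\CM}
\]
has the interpolation property of Proposition \ref{prp:exist}. It is unique by the density of $\mathcal A$.

By \eqref{eq:product}, we have
\[
L_p^+(\pi,\eta)L_p^-(\pi\otimes\varepsilon,\chi)=c\,\bL^{\Eis}(\cyc\cdot\chi/\eta,\eta)
\]
for finite order characters of signs $\delta$ and $-\delta$, and hence for all continuous characters of these signs. Take $\chi=\eta\cdot\cyc^{-1}$. Theorem \ref{thm:measure} then gives
\[
L_p(\pi_K,\eta\circ\Nm)=c\,\bL^{\CM}(1,\eta)=\frac{\sqrt{-D}}2\,L_p^+(\pi,\eta)L_p^-(\pi\otimes\varepsilon,\eta\cdot\cyc^{-1}).\qedhere
\]
\end{proof}

\subsection{Proofs of corollaries}\label{3.2}

\begin{proof}[Proof of Corollary \ref{cor:zero}]
The first assertion follows from Theorem \ref{thm:main} and Lemma \ref{lmm:LW}. If $\xi_2\eta_p$ is trivial, then $\gamma_p(s,\xi_2\eta_p)$ has a pole at $s=1$, so $e^+(\eta_p)=0$. For the adjoint lift, $\delta=1$ and the Satake parameters at $p$ are $\alpha/\beta$, $1$ and $\beta/\alpha$, where $\alpha,\beta$ are the unit and non-unit roots of the Hecke polynomial. Hence $\pi$ is nearly ordinary and $\xi_2$ is trivial.
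\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nv}]
Replacing $\pi$ by $\pi\otimes\varepsilon$ if necessary, we may assume $\delta=1$. Let $\eta$ run over the characters trivial on the torsion subgroup of $\Z_p^\times$. By \eqref{eq:nonzero}, both factors in Theorem \ref{thm:main} define nonzero elements of the domain $R[[1+p\Z_p]]\otimes\Q$. Hence the image of $L_p(\pi_K)$ in $R[[\Gamma]]\otimes\Q$ is nonzero.

Twist this image by $\Psi_0$, choose a basis of $\Gamma$ and rescale. We obtain a series $F=\sum_jF_j(X)Y^j\in R[[X,Y]]$ which is nonzero modulo the maximal ideal of $R$. If $L(1,\pi_K\otimes\Psi_0\chi)=0$, then $F(\zeta-1,\zeta'-1)=0$, where $\zeta,\zeta'$ are the values of $\chi$ on the basis. It remains to count such pairs of $p^n$-th roots of unity.

Choose $j$ such that $F_j$ has nonzero reduction, of order of vanishing $l$. Put $e_m=(p-1)p^{m-1}$. There is $m_0\ge1$ such that $v_p(F_j(\zeta-1))=l/e_m$ whenever $\zeta$ has order $p^m$ with $m\ge m_0$. Consider the zeros of $F(\zeta-1,Y)$ in the open unit disc. By the Newton polygon, after removing at most $j$ of them, the rest have total valuation at most $l/e_m$. Since $v_p(\zeta'-1)\ge1/e_n$, there are at most $j+le_n/e_m$ possible $\zeta'$. There are $e_m$ roots of unity of order $p^m$, so the total number of pairs is at most
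\[
p^{m_0+n}+\sum_{m=m_0}^n(je_m+le_n)=O(np^n).\qedhere
\]
\end{proof}

\begin{thebibliography}{LLSS}

\bibitem[Ba]{Ba} A. Baker, \emph{Transcendental number theory}, Cambridge University Press, 1975.

\bibitem[BW]{BW} D. Barrera Salazar and C. Williams, \emph{Overconvergent cohomology, $p$-adic $L$-functions and families for $\GL(2)$ over CM fields}, arXiv:2108.09191.

\bibitem[BDV]{BDV} M. Bertolini, H. Darmon and R. Venerucci, \emph{Heegner points and Beilinson--Kato elements: a conjecture of Perrin-Riou}, Adv. Math. \textbf{398} (2022).

\bibitem[BDP]{BDP} A. Betina, M. Dimitrov and A. Pozzi, \emph{On the failure of Gorensteinness at weight 1 Eisenstein points of the eigencurve}, Amer. J. Math. \textbf{144} (2022).

\bibitem[Bo]{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Birkh\"auser, 1981.

\bibitem[BRS]{BRS} K. B\"uy\"ukboduk, \'O. Rivero and R. Sakamoto, \emph{Wall-crossing and $p$-adic Artin formalism for $\mathrm{GSp}_4\times\GL_2\times\GL_2$}, arXiv:2509.20887.

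\bibitem[BS]{BS} K. B\"uy\"ukboduk and R. Sakamoto, \emph{On the Artin formalism for triple product $p$-adic $L$-functions}, arXiv:2501.06541.

\bibitem[Cl]{Cl} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[Co]{Co} J. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, in Lectures on automorphic $L$-functions, Fields Inst. Monogr. 20, 2004.

\bibitem[Da]{Da} S. Dasgupta, \emph{Factorization of $p$-adic Rankin $L$-series}, Invent. Math. \textbf{205} (2016).

\bibitem[dS]{dS} E. de Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.

\bibitem[Gr]{Gr} B. Gross, \emph{On the factorization of $p$-adic $L$-series}, Invent. Math. \textbf{57} (1980).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. \textbf{38} (1976).

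\bibitem[Ja]{Ja} F. Januszewski, \emph{Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values}, arXiv:1708.02616.

\bibitem[KS]{KS} H. Kasten and C.-G. Schmidt, \emph{The critical values of Rankin--Selberg convolutions}, Int. J. Number Theory \textbf{9} (2013).

\bibitem[KMS]{KMS} D. Kazhdan, B. Mazur and C.-G. Schmidt, \emph{Relative modular symbols and Rankin--Selberg convolutions}, J. Reine Angew. Math. \textbf{519} (2000).

\bibitem[Ke]{Ke} D. Kersey, \emph{Modular units inside cyclotomic units}, Ann. of Math. \textbf{112} (1980).

\bibitem[KL]{KL} D. Kubert and S. Lang, \emph{Modular units}, Springer, 1981.

\bibitem[LLSS]{LLSS} J.-S. Li, D. Liu, F. Su and B. Sun, \emph{Rankin--Selberg convolutions for $\GL(n)\times\GL(n)$ and $\GL(n)\times\GL(n-1)$ for principal series representations}, arXiv:2109.05272.

\bibitem[Lo]{Lo} D. Loeffler, \emph{Spherical varieties and norm relations in Iwasawa theory}, J. Th\'eor. Nombres Bordeaux \textbf{33} (2021).

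\bibitem[LW]{LW} D. Loeffler and C. Williams, \emph{$P$-adic $L$-functions for $\GL(3)$}, arXiv:2111.04535.

\bibitem[Ma98]{Ma98} J. Mahnkopf, \emph{Modular symbols and values of $L$-functions on $\GL_3$}, J. Reine Angew. Math. \textbf{497} (1998).

\bibitem[Ma05]{Ma05} J. Mahnkopf, \emph{Cohomology of arithmetic groups, parabolic subgroups and the special values of $L$-functions on $\GL_n$}, J. Inst. Math. Jussieu \textbf{4} (2005).

\bibitem[PR]{PR} J. Polo and \'O. Rivero, \emph{Irregular weight-one Eisenstein series and Euler systems}, arXiv:2611.17210.

\bibitem[Su]{Su} B. Sun, \emph{The nonvanishing hypothesis at infinity for Rankin--Selberg convolutions}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem[We]{We} A. Weil, \emph{Elliptic functions according to Eisenstein and Kronecker}, Springer, 1976.

\end{thebibliography}

\end{document}
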